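\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithmicx,algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title{Finding Ryser Covers Efficiently}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that, given a 3-partite 3-uniform hypergraph, finds a matching $M$ and a vertex cover of size at most $2|M|$. The existence of such a pair is Aharoni's theorem, the case $r=3$ of Ryser's conjecture. Its known proofs are topological, and Graf and Haxell asked for an algorithmic version. Our proof is elementary and loses nothing in the constant. We also give a polynomial-time algorithm for the Aharoni--Berger extension of the theorem to three arbitrary matroids, and a version for independent transversals in general graphs.
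\end{abstract}

\section{Introduction}

Let $H$ be an $r$-uniform hypergraph. It is {\it $r$-partite} if its vertex set is divided into $r$ parts, each meeting every edge exactly once. A {\it matching} is a set of disjoint edges, and a {\it cover} is a set of vertices meeting every edge. We write $\nu(H)$ for the largest size of a matching and $\tau(H)$ for the smallest size of a cover. Ryser's conjecture (see~\cite{Henderson}) asserts that $\tau(H)\le(r-1)\nu(H)$ for $r$-partite $H$. For $r=2$ this is K\H onig's theorem, and counterexamples for large $r$ have recently been announced~\cite{OpenAI}. The case $r=3$ was settled by Aharoni~\cite{Aharoni2001}.

\begin{theorem}\label{aharoni}
Every 3-partite 3-uniform hypergraph $H$ satisfies $\tau(H)\le2\nu(H)$.
\end{theorem}

Aharoni deduced Theorem~\ref{aharoni} from the hypergraph version of Hall's theorem due to Aharoni and Haxell~\cite{AH}, which rests on Sperner's lemma. Topological methods were also used to extend it to three matroids (Aharoni and Berger~\cite{AB}) and to characterise the case of equality (Haxell, Narins and Szab\'o~\cite{HNS}). These arguments give no efficient way of finding the matching and the cover.

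The situation is different for Haxell's domination criterion for independent transversals, which has a combinatorial proof~\cite{Haxell1995}. Building on work of Annamalai~\cite{Annamalai}, Graf and Haxell~\cite{GH} turned that proof into a polynomial-time algorithm for $r$-claw-free graphs, with an arbitrarily small loss in the constant (see also~\cite{GHH,HH}). They closed their paper by asking for algorithmic versions of the results that have only topological proofs, and they singled out Theorem~\ref{aharoni}. As they noted, the best available algorithm came from a combinatorial argument of Haxell~\cite{HaxellRyser}, and it has $5/2$ in place of $2$. We know of no later improvement.

Linear programming does not close this gap. F\"uredi~\cite{Furedi} showed that the fractional cover number satisfies $\tau^*\le2\nu$, and this was made algorithmic by Chan and Lau~\cite{ChanLau} and, for three matroids with weights, by Linhares, Olver, Swamy and Zenklusen~\cite{LOSZ}. However, rounding the fractional cover by Lov\'asz's bound $\tau\le\frac32\tau^*$~\cite{Lovasz1975} gives only the factor $3$. Recently Arndt, Moseley, Pruhs, Swamy and Zlatin~\cite{AMPSZ} made a different theorem of~\cite{AB} constructive, namely the one on colouring the intersection of two matroids.

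In this paper we answer the question about Theorem~\ref{aharoni} in full. Our main theorem is the following.

\begin{theorem}\label{main}
There is a deterministic algorithm that takes as input a 3-partite 3-uniform hypergraph with $n$ edges, together with its three parts, and finds in time $O(n^4)$ a matching $M$ and a cover $W$ such that $|W|\le2|M|$.
\end{theorem}

In particular, for every $k\ge1$ we can find either $k$ disjoint edges or a cover of size at most $2(k-1)$, which is the form of the problem posed in~\cite{GH}. The only outside result used in the proof is K\H onig's theorem. To our knowledge, this is the first proof of Theorem~\ref{aharoni} that avoids topology.

With more work the method applies to arbitrary matroids. The existence of the sets in the next theorem is the matroidal Ryser theorem of~\cite{AB}. Our proof does not use that result.

\begin{theorem}\label{three}
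There is a deterministic algorithm that takes as input three matroids on a set $E$, given by oracles for their rank functions $r_0,r_1,r_2$, and finds in time polynomial in $|E|$ a set $I$ independent in all three and a partition $E=E_0\cup E_1\cup E_2$ such that
$$r_0(E_0)+r_1(E_1)+r_2(E_2)\le2|I|.$$
\end{theorem}

We derive Theorem~\ref{main} from a statement about general graphs. Let $G$ be a graph with vertex partition $(V_1,\dots,V_m)$. A {\it partial independent transversal} (PIT) is an independent set with at most one vertex in each class. A {\it selector} is any procedure that, given a set $\cB$ of classes, returns an independent set of $G$ contained in $\bigcup\cB$. We write $N(v)$ for the set of neighbours of $v$, and $f(X)=\sum_{v\in X}f(v)$.

\begin{theorem}\label{pit}
There is an algorithm FindPIT that takes as input a graph $G$ with vertex partition $(V_1,\dots,V_m)$ and a selector, and finds a PIT $M$, a set $\cB$ of classes and a function $f:V(G)\to\{0,\frac12,1\}$ such that:
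\begin{enumerate}
\item $f(N(z))\ge1$ for every $z$ in the set $J$ that the selector returned for $\cB$, and
\item $f(V(G))=|M|-\frac12(m-|\cB|)$.
\end{enumerate}
It calls the selector at most $(m+1)^2$ times, and its remaining running time is polynomial in $|V(G)|$ and $m$.
\end{theorem}

No bound on degrees or claws is needed. For comparison, the deficiency form of the Aharoni--Haxell theorem (see~\cite{AH,Aharoni2001,Meshulam}) gives a PIT $M$ and a set $\cB$ such that every independent subset of $\bigcup\cB$ is dominated by at most $|M|-(m-|\cB|)$ vertices. Theorem~\ref{pit} is weaker than this, since $f$ is half-integral and a class outside $\cB$ saves only $\frac12$. We do not obtain an algorithm for the full Aharoni--Haxell theorem. The saving of $\frac12$ is, however, exactly what Ryser's bound requires.

Several ingredients come from earlier work. The passage from independent transversals to covers through K\H onig's theorem is Aharoni's~\cite{Aharoni2001}, and the idea of measuring progress against one independent set $J$ is from~\cite{AH}. The structure we maintain is a relative of Haxell's alternating trees~\cite{Haxell1995}, called constellations in~\cite{GH}. The new step is to leave this structure unrooted and to rebuild it around $J$ by exchanges in a forest.

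The paper is organised as follows. Section~\ref{over} gives an overview, and Section~\ref{prelims} introduces the structure used by the algorithm. FindPIT is described in Section~\ref{algs} and analysed in Section~\ref{analysis}, where Theorems~\ref{pit} and~\ref{main} are proved. Section~\ref{matroids} proves a generalisation of Theorem~\ref{three}. Applications appear in Section~\ref{apps} and open questions in Section~\ref{concrem}.

\section{Setup and Overview}\label{over}

For a set $X$ we abbreviate $X\cup\{x\}$ and $X\setminus\{x\}$ to $X+x$ and $X-x$. In a vertex-partitioned graph, $c(v)$ denotes the class containing $v$. Edges inside classes are allowed.

Let $H$ be 3-partite with parts $A$, $B$ and $C$. We may assume that $H$ has no isolated vertices. Let $G^H$ be the graph whose vertices are the edges of $H$, two of them being adjacent when they share a vertex of $B\cup C$. For $a\in A$ let $V_a$ be the set of edges containing $a$. The sets $V_a$ partition $V(G^H)$ into $m=|A|$ classes, and the PITs are exactly the matchings of $H$.

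The {\it link} of a set $\cB$ of classes is the bipartite multigraph on $B\cup C$ obtained by deleting the $A$-vertex from each edge in $\bigcup\cB$. Its matchings correspond to the independent subsets of $\bigcup\cB$. If $J$ is a maximum matching of the link, then by K\H onig's theorem $H$ has a cover of size $|J|+(m-|\cB|)$. We therefore look for $M$ and $\cB$ with
\begin{equation}\label{goal}
|J|+(m-|\cB|)\le2|M|.
\end{equation}

The usual alternating tree starts from the classes missed by $M$. If a vertex $x$ in a class of the tree has a single neighbour $y$ in $M$, then the pair $xy$ is recorded and $c(y)$ joins the tree. Such a pair can occupy three vertices of the link, and so it can meet three edges of $J$. Inequality~\eqref{goal} allows only two. We make three changes to this procedure.

\begin{enumerate}
\item Forget the root. We regard each pair $xy$ as an undirected edge joining $c(x)$ to $c(y)$. These edges form a forest on $\cB$, and any one class of each component can be left uncovered.
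\item Align the pairs with $J$. A pair containing a member of $J$ meets at most two edges of $J$. If $z\in J$ conflicts with just one pair, then either $z$ can replace a vertex of that pair while the forest remains a forest, or $M$ can be enlarged.
\item Do not follow a vertex that conflicts with two different pairs or leftover vertices of $M$. We charge half of it to each. An unaligned pair then receives at most $2$, and a leftover vertex of $M$ receives at most $1$, as~\eqref{goal} requires.
\end{enumerate}

Exchanges do not alter $\cB$, so $J$ stays fixed while they are made. Progress is then measured by three integers between $0$ and $m$: the size of $M$, the number of pairs, and the number of aligned pairs.

\section{Preliminaries}\label{prelims}

In this section and the next two, $G$ is an arbitrary graph with vertex partition $(V_1,\dots,V_m)$.

\begin{definition}\label{frame}
A {\it frame} $\cF=(P,S)$ consists of a set $P$ of edges of $G$, called {\it pairs}, and a set $S$ of vertices, called {\it singles}. Its {\it pieces} are the pairs and the sets $\{y\}$ with $y\in S$, and $V(\cF)$ is their union. We write $\cB(\cF)$ for the set of classes containing no single. We require the following.
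\begin{enumerate}
\item[(F1)] The pieces are disjoint, and no edge of $G$ joins two different pieces.
\item[(F2)] The singles lie in distinct classes, and both vertices of every pair lie in $\bigcup\cB(\cF)$.
\item[(F3)] The multigraph $T(\cF)$ on $\cB(\cF)$ that has an edge $c(x)c(y)$ for each pair $xy$ is a forest. In particular it has no loops or parallel edges.
\end{enumerate}
The {\it size} of $\cF$ is $|\cF|=|P|+|S|$.
\end{definition}

If $M$ is a PIT then $(\emptyset,M)$ is a frame of size $|M|$. Conversely, a frame contains PITs of its own size, and we have some freedom in choosing which classes they miss.

\begin{lemma}\label{extract}
Let $\cF$ be a frame, and let $\cR\subseteq\cB(\cF)$ contain at most one class from each component of $T(\cF)$. Then $V(\cF)$ contains a PIT of size $|\cF|$ that meets no class of $\cR$.
\end{lemma}
\begin{proof}[Proof:]
Choose a root in each component of $T(\cF)$, using the class of $\cR$ if there is one. From each pair take the vertex whose class is farther from the root. This selects one vertex in each non-root class of $\cB(\cF)$ and none in the roots. Add all the singles. The resulting set has one vertex in each piece, so it is independent by (F1). It is a PIT by (F2).
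\end{proof}

We write $\text{Extract}(\cF,\cR)$ for the PIT constructed in this proof. Note that $|\cF|\le m$ for every frame.

\begin{definition}\label{active}
Let $\cF$ be a frame and let $J\subseteq\bigcup\cB(\cF)$ be independent. A pair is {\it aligned} if it contains a vertex of $J$. A vertex $z\in J$ is {\it active} if it has no neighbour in an aligned pair, and it has neighbours in at most one piece.
\end{definition}

An active vertex $z$ does not belong to $V(\cF)$. Indeed, it is not a single because $c(z)\in\cB(\cF)$. If it belonged to a pair, then that pair would be aligned and would contain a neighbour of $z$.

\begin{definition}\label{weights}
For $\cF$ and $J$ as above, the function $f_{\cF,J}$ gives weight $1$ to the vertex outside $J$ in each aligned pair. It gives weight $\frac12$ to each single and to both vertices of each unaligned pair. All other vertices have weight $0$.
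\end{definition}

\section{Algorithms}\label{algs}

The algorithm FindPIT has one subroutine, Insert.

\subsection{Insert}

Insert takes a frame $\cF=(P,S)$ and an active vertex $z$, and returns a new frame. It performs an {\it augmentation} (lines 3 and 13), a {\it growth step} (line 5) or an {\it exchange} (line 10).

\begin{algorithmic}[1]
\Function{Insert}{$\cF,z$}
\If{$z$ has no neighbour in $V(\cF)$}
  \State \Return $(\emptyset,\ \text{Extract}(\cF,\{c(z)\})+z)$
\ElsIf{$z$ has a neighbour $y\in S$}
  \State \Return $(P+zy,\ S-y)$
\EndIf
\State Let $xy$ be the pair containing the neighbours of $z$ in $V(\cF)$
\State $\cF':=(P-xy,\ S)$
\If{some $w\in\{x,y\}\cap N(z)$ has $c(w),c(z)$ in different components of $T(\cF')$}
  \State \Return $(P-xy+zw,\ S)$
\EndIf
\State Name the vertices of the pair so that $x\in N(z)$
\State \Return $(\emptyset,\ \text{Extract}(\cF',\{c(z),c(y)\})+z+y)$
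\EndFunction
\end{algorithmic}

\subsection{FindPIT}

FindPIT works in {\it rounds}, each of which is one pass through the loop in line 3. A round calls the selector once, and then makes exchanges until it reaches an augmentation or a growth step, or runs out of active vertices.

\begin{algorithmic}[1]
\Function{FindPIT}{$G;V_1,\dots,V_m$}
\State $\cF:=(\emptyset,\emptyset)$
\Loop
  \State $J:=$ the set returned by the selector for $\cB(\cF)$
  \Repeat
    \If{no vertex of $J$ is active}
      \State \Return $\text{Extract}(\cF,\emptyset)$, $\cB(\cF)$ and $f_{\cF,J}$
    \EndIf
    \State $\cF:=\text{Insert}(\cF,z)$ for an active vertex $z$
  \Until{the last call to Insert was not an exchange}
\EndLoop
\EndFunction
\end{algorithmic}

\section{Analysis}\label{analysis}

We first show that every call to Insert makes progress, and then that the algorithm can stop when no such call is possible.

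\begin{lemma}\label{insert}
Let $z\in J$ be active for the frame $\cF=(P,S)$. Then {\rm Insert}$(\cF,z)$ returns a frame. Moreover:
\begin{enumerate}
\item an augmentation increases $|\cF|$ by one,
\item a growth step preserves $|\cF|$ and increases $|P|$ by one, and
\item an exchange preserves $|\cF|$, $|P|$ and $\cB(\cF)$, and increases the number of aligned pairs by one.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof:]
Recall that $z\notin V(\cF)$ and $c(z)\in\cB(\cF)$. In line 3, the extracted PIT has size $|\cF|$, misses $c(z)$ and contains no neighbour of $z$. So adding $z$ gives a PIT of size $|\cF|+1$.

In line 5, the single $y$ is the only neighbour of $z$ in $V(\cF)$, so (F1) holds for the new frame. The class $c(y)$ contains no other vertex of $V(\cF)$. It joins $\cB(\cF)$ as a leaf of the forest attached to $c(z)$. Hence (F2) and (F3) hold.

Suppose now that line 7 is reached. The pair $xy$ is unaligned because $z$ is active. Clearly $\cF'$ is a frame with $\cB(\cF')=\cB(\cF)$, and none of $x,y,z$ has a neighbour in $V(\cF')$. Since $T(\cF)$ is a forest, $c(x)$ and $c(y)$ lie in different components of $T(\cF')$.

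In line 10, the new edge $c(z)c(w)$ joins two different components of $T(\cF')$, so the result is a frame. The unaligned pair $xy$ has been replaced by the aligned pair $zw$.

Finally suppose that the test in line 9 fails, and let $x\in N(z)$. Then $c(z)$ lies in the component of $c(x)$ in $T(\cF')$, and so not in the component of $c(y)$. As the test failed, $y$ is not adjacent to $z$. Lemma~\ref{extract} gives a PIT of size $|\cF|-1$ in $V(\cF')$ that misses both $c(z)$ and $c(y)$. Adding $z$ and $y$ gives a PIT of size $|\cF|+1$.
\end{proof}

\begin{lemma}\label{stop}
Suppose that no vertex of $J$ is active for $\cF=(P,S)$, and let $f=f_{\cF,J}$. Then $f(N(z))\ge1$ for every $z\in J$, and $f(V(G))=|\cF|-\frac12(m-|\cB(\cF)|)$.
\end{lemma}
\begin{proof}[Proof:]
Let $z\in J$. If $z$ has a neighbour in an aligned pair, then this neighbour is outside the independent set $J$, and so it has weight $1$. Otherwise $z$ has neighbours in two different pieces, neither of which is an aligned pair. These two neighbours have weight $\frac12$ each.

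Every pair has total weight $1$, so $f(V(G))=|P|+\frac12|S|=|\cF|-\frac12|S|$. By (F2) we have $|S|=m-|\cB(\cF)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pit}:]
Exchanges preserve $\cB(\cF)$, so throughout a round $J$ is the set that the selector returned for the current $\cB(\cF)$. By Lemma~\ref{insert}(3), a round contains at most $m$ exchanges. By parts (1) and (2) of that lemma, every round except the last increases $(|\cF|,|P|)$ lexicographically. Both coordinates lie between $0$ and $m$, so there are at most $(m+1)^2$ rounds. Each step clearly takes polynomial time. The output has the required properties by Lemmas~\ref{extract} and~\ref{stop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}:]
Run FindPIT on $G^H$, with the selector that returns a maximum matching of the link. Let $M$, $\cB$ and $f$ be the output, and let $J$ be the matching returned for $\cB$. An edge of $H$ has only two vertices in $B\cup C$, so every vertex of $G^H$ has at most two neighbours in $J$. Therefore
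$$|J|\le\sum_{z\in J}f(N(z))=\sum_{v\in V(G^H)}f(v)\,|N(v)\cap J|\le2f(V(G^H))=2|M|-(m-|\cB|).$$
By K\H onig's theorem, the link of $\cB$ has a vertex cover $W_0$ with $|W_0|=|J|$. Then $W=W_0\cup\{a\in A:V_a\notin\cB\}$ is a cover of $H$, and $|W|\le2|M|$.

Since $m\le n$, there are $O(n^2)$ rounds. In each round the augmenting path algorithm finds $J$ and $W_0$ in time $O(n^2)$. Each vertex of $B\cup C$ lies in at most two members of $V(\cF)$, by (F1). If we store these members, then finding an active vertex and running Insert take time $O(n)$, and this happens $O(n)$ times per round. The total time is $O(n^4)$.
\end{proof}

\section{Matroids}\label{matroids}

We prove Theorem~\ref{three} in a more general form. A {\it 2-polymatroid} on $E$ is an integer-valued, non-decreasing, submodular function $g$ on the subsets of $E$, with $g(\emptyset)=0$ and $g(\{e\})\le2$ for all $e$. A set $N$ is a {\it $g$-matching} if $g(N)=2|N|$. Subsets of $g$-matchings are $g$-matchings. In this section a {\it selector} is a procedure that, given $U\subseteq E$, returns a $g$-matching contained in $U$.

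\begin{theorem}\label{poly}
There is an algorithm FindFlat that takes as input a matroid $\cM$ on $E$ with rank function $r$, a 2-polymatroid $g$ on $E$ and a selector. It finds a $g$-matching $I$ that is independent in $\cM$, and a set $Q\subseteq E$, such that
$$r(Q)+|N|\le2|I|,$$
where $N$ is the $g$-matching that the selector returned for $E\setminus Q$. It calls the selector at most $(|E|+1)^2$ times. The number of other steps, including evaluations of $r$ and $g$, is polynomial in $|E|$.
\end{theorem}

We use the fact that an integer-valued submodular function given by an oracle can be minimised in polynomial time~\cite{Schrijver}. We write $\cl$ for closure in $\cM$, and define
$$\varphi(X)=g(X)-|X|,\qquad h_Z(T)=r(T)+\varphi(Z\setminus T),\qquad \val(Z)=\min_{T\subseteq Z}h_Z(T).$$
The functions $\varphi$ and $h_Z$ are submodular, so $\val(Z)$ can be computed in polynomial time. Adding one element to $X$ changes $\varphi(X)$ by $-1$, $0$ or $1$. Also $\varphi(X)=|X|$ exactly when $X$ is a $g$-matching. For the hypergraph of Section~\ref{over}, $g(X)$ is the number of vertices of $B\cup C$ covered by $X$, and $\varphi$ is the number of vertices minus the number of edges in a subgraph of the link.

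We will need the following observation.
\begin{equation}\label{coloop}
\text{If $S\subseteq Z$ and $\varphi(Z\setminus S)=\varphi(Z)-|S|$, then $\varphi(X)=\varphi(X\setminus S)+|X\cap S|$ for all $X\subseteq Z$.}
\end{equation}
Indeed, when the elements of $S$ are deleted from $Z$ in any order, each deletion must lower $\varphi$ by $1$. So $\varphi(Z)-\varphi(Z-u)=1$ for $u\in S$. By submodularity, $\varphi(X)-\varphi(X-u)=1$ whenever $u\in X\cap S$ and $X\subseteq Z$.

\subsection{Scaffolds}

The first lemma plays the role of Lemma~\ref{extract}.

\begin{lemma}\label{mextract}
Given $Z\subseteq E$ and an integer $k$ with $\val(Z)\ge k\ge1$, we can find in polynomial time a $g$-matching of size $k$ that is independent in $\cM$.
\end{lemma}
\begin{proof}[Proof:]
Delete elements from $Z$ one at a time for as long as $\val(Z)\ge k$ can be maintained. We show that the final set $Z$ is as required. It is nonempty because $\val(\emptyset)=0$.

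For each $u\in Z$ there is a set $T_u\subseteq Z-u$ with $r(T_u)+\varphi((Z-u)\setminus T_u)\le k-1$. Both $h_Z(T_u)$ and $h_Z(T_u+u)$ exceed the left side by at most $1$, and both are at least $k$. Hence both equal $k$, and $r(T_u+u)=r(T_u)+1$.

Let $\mathcal L$ be the family of sets $T\subseteq Z$ with $h_Z(T)=k$. By submodularity, $\mathcal L$ is closed under union and intersection, and $r(T)+r(T')=r(T\cap T')+r(T\cup T')$ for $T,T'\in\mathcal L$. It contains $\emptyset=\bigcap_uT_u$ and $Z=\bigcup_u(T_u+u)$.

Let $T\in\mathcal L$ be nonempty, and let $T'$ be a maximal proper subset of $T$ in $\mathcal L$. Suppose $T\setminus T'$ contains distinct elements $u$ and $v$. One of $T_u$ and $T_u+u$, say $X$, contains exactly one of them. Then $T'\cup(X\cap T)$ contradicts the choice of $T'$. So $T'=T-u$ for some $u$. Applying the identity for $r$ to $T_u\cup T'$ and $T$, and then to $T_u\cup T'$ and $T_u+u$, gives
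$$r(T)-r(T')=r(T_u\cup T)-r(T_u\cup T')=r(T_u+u)-r(T_u)=1.$$
By induction every member of $\mathcal L$ is independent in $\cM$. Thus $|Z|=h_Z(Z)=k$, and $\varphi(Z)=h_Z(\emptyset)=k=|Z|$.
\end{proof}

In the following analogue of a frame, $S$ corresponds to the singles and $Z\setminus S$ to the vertices in pairs.

\begin{definition}\label{scaffold}
A {\it scaffold of value $k$} is a pair $(Z,S)$ with $S\subseteq Z\subseteq E$ and $\varphi(Z)=k$ such that:
\begin{enumerate}
\item[(S1)] $S$ is independent in $\cM$, and $Z\setminus S$ is disjoint from $\cl(S)$,
\item[(S2)] $\varphi(X)\ge0$ for all $X\subseteq Z$, and
\item[(S3)] $h_Z(T)\ge k$ for all $T\subseteq Z$, with equality if and only if $T\subseteq S$.
\end{enumerate}
\end{definition}

If $I$ is a $g$-matching that is independent in $\cM$, then $(I,I)$ is a scaffold of value $|I|$. In any scaffold $h_Z(S)=k$, so~\eqref{coloop} applies to $S$ and $Z$.

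\begin{lemma}\label{add}
Let $(Z,S)$ be a scaffold of value $k$, and let $e\in E\setminus\cl(S)$ satisfy $g(Z+e)>g(Z)$. Put $Z'=Z+e$. Then either $\val(Z')\ge k+1$, or $(Z',S')$ is a scaffold of value $k$, where $S'=\{v\in S:\varphi(Z'-v)=k-1\}$.
\end{lemma}
\begin{proof}[Proof:]
Let $\delta=\varphi(Z')-\varphi(Z)$, so that $\delta\in\{0,1\}$. By submodularity, $\varphi(X+e)\ge\varphi(X)+\delta$ for all $X\subseteq Z$. Hence (S2) holds for $Z'$, and $h_{Z'}(T)\ge h_Z(T)+\delta$ for all $T\subseteq Z$. We also have
$$h_{Z'}(T+e)=r(T+e)+\varphi(Z\setminus T)\ge k+1\qquad\text{for all }T\subseteq Z.$$
This follows from (S3) if $T\not\subseteq S$, and from (S3) and $e\notin\cl(S)$ if $T\subseteq S$. So if $\delta=1$ then $\val(Z')\ge k+1$.

Suppose $\delta=0$. Then the minimum of $h_{Z'}$ is $h_{Z'}(\emptyset)=k$, and every minimiser is a subset of $S$. The minimisers are closed under union, so there is a largest one, $S^*$. It is independent, so $\varphi(Z'\setminus S^*)=k-|S^*|$. By~\eqref{coloop}, every subset of $S^*$ is a minimiser. Considering one-element sets shows that $S^*=S'$, and so (S3) holds. Finally, $S'$ is independent, and no element of $S\setminus S'$ or $Z'\setminus S$ lies in $\cl(S')$. This gives (S1).
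\end{proof}

\subsection{Deleting an element}

The next lemma replaces both the exchange step and the charging argument of Section~\ref{analysis}.

\begin{lemma}\label{delete}
Let $(Z,S)$ be a scaffold of value $k$. Let $N$ be a $g$-matching such that $|N|>2k-|S|$ and $g(Z+e)=g(Z)$ for all $e\in N$. Then there is $u\in Z\setminus(S\cup N)$ such that either $\val(Z-u)\ge k+1$, or $(Z-u,S)$ is a scaffold of value $k$.
\end{lemma}
\begin{proof}[Proof:]
Let $Y=Z\setminus S$ and $t=\varphi(Y)=k-|S|$. For $T\subseteq Y$ define
$$\rho(T)=r(T\cup S)-|S|,\qquad \mu(T)=t-\varphi(Y\setminus T),\qquad d(T)=|T|-\mu(T).$$
Then $\rho$ is a matroid rank function, and $\rho(\{u\})=1$ for all $u\in Y$ by (S1). The function $\mu$ is supermodular with $\mu(\emptyset)=0$, and $\mu(T)\le t$ by (S2). Adding one element changes $\mu$ by at most $1$. Hence $d$ is non-decreasing and submodular, with $d(\emptyset)=0$ and $d(\{u\})\le2$. Applying (S3) to $T\cup S$ gives
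\begin{equation}\label{strict}
\rho(T)\ge\mu(T)+1\qquad\text{for all nonempty }T\subseteq Y.
\end{equation}
Call a nonempty set $T\subseteq Y$ {\it tight} if equality holds in~\eqref{strict}. Note that tight sets satisfy $\mu(T)\ge0$. A {\it witness} for $u$ is a set $W\ni u$ such that $W$ and $W-u$ are both tight and $\mu(W)=\mu(W-u)+1$.

\begin{claim}\label{nowitness}
If $u\in Y$ has no witness, then either $\val(Z-u)\ge k+1$ or $(Z-u,S)$ is a scaffold of value $k$.
\end{claim}
\begin{proof}[Proof:]
Let $T\subseteq Y-u$ be nonempty, and suppose that $\rho(T)\le\mu(T+u)$. Then by~\eqref{strict},
$$\rho(T)\le\mu(T+u)\le\mu(T)+1\le\rho(T)\quad\text{and}\quad\mu(T+u)+1\le\rho(T+u)\le\rho(T)+1.$$
All these inequalities must be equalities, which makes $T+u$ a witness for $u$. So in fact $\rho(T)\ge\mu(T+u)+1$ for every nonempty $T\subseteq Y-u$.

Now let $T\subseteq Y-u$ and $S_1\subseteq S$ be arbitrary. By~\eqref{coloop},
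$$h_{Z-u}(T\cup S_1)=r(T\cup S_1)+|S\setminus S_1|+\varphi(Y\setminus(T+u))\ge k+\rho(T)-\mu(T+u).$$
This is at least $k+1$ if $T\ne\emptyset$. If $T=\emptyset$, then $h_{Z-u}(S_1)=k-\mu(\{u\})=\varphi(Z-u)$. By~\eqref{strict} we have $\mu(\{u\})\le0$. If $\mu(\{u\})=-1$ then $\val(Z-u)\ge k+1$. If $\mu(\{u\})=0$ then $(Z-u,S)$ satisfies (S3) with value $k$, and it inherits (S1) and (S2).
\end{proof}

\begin{claim}\label{uncross}
\begin{enumerate}
\item[(a)] If $X$ and $X'$ are tight and intersect, then $X\cap X'$ and $X\cup X'$ are tight, and $\mu(X)+\mu(X')=\mu(X\cap X')+\mu(X\cup X')$.
\item[(b)] Let $W$ be a witness for $u$, and let $L$ be a tight set meeting $W-u$. If $u\in L$ then $L\cap W$ is a witness for $u$. If $u\notin L$ then $L\cup W$ is a witness for $u$.
\item[(c)] If $X_1,\dots,X_q$ are disjoint nonempty subsets of a tight set $X$, then $\sum_i\mu(X_i)\le\mu(X)$.
\end{enumerate}
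\end{claim}
\begin{proof}[Proof:]
The functions $\rho$ and $-\mu$ are submodular. Their sum equals $1$ on $X$ and $X'$, and is at least $1$ on $X\cap X'$ and $X\cup X'$. So both submodular inequalities are equalities, which proves (a).

In (b), the intersections and unions of $L$ with $W$ and with $W-u$ are tight by (a). If $u\in L$, then (a) applied to $L\cap W$ and $W-u$ gives $\mu(L\cap W)-\mu((L\cap W)-u)=\mu(W)-\mu(W-u)=1$. If $u\notin L$, then (a) applied to $W$ and $L\cup(W-u)$ gives $\mu(L\cup W)-\mu((L\cup W)-u)=1$ in the same way.

For (c) we may assume $q\ge1$. Supermodularity and~\eqref{strict} give
$$\textstyle\sum_i\mu(X_i)\le\mu(\bigcup_iX_i)\le\rho(\bigcup_iX_i)-1\le\rho(X)-1=\mu(X).$$
\end{proof}

For $X\subseteq Y$, let $K(X)$ be the set of elements that have a witness contained in $X$.

\begin{claim}\label{fewwitnesses}
Every tight set $X$ satisfies $d(K(X))\le2\mu(X)$.
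\end{claim}
\begin{proof}[Proof:]
We use induction on $|X|$. If $X$ has no proper tight subset then $K(X)=\emptyset$, and we are done. Otherwise there are two cases.

\medskip\noindent{\bf Case 1.} $X$ is a witness for some element $u$.

Let $L=X-u$. Suppose that $v\in K(X)\setminus K(L)$ with $v\ne u$, and let $W\subseteq X$ be a witness for $v$. Since $v\in L$ and $v\notin K(L)$, Claim~\ref{uncross}(b) shows that $L$ does not meet $W-v$. Hence $W=\{u,v\}$. As $\mu(W)=\mu(\{u\})+1$, we have $d(\{u,v\})=d(\{u\})$. This holds for every such $v$, so submodularity gives $d(K(X)\setminus K(L))\le d(\{u\})\le2$. Therefore $d(K(X))\le2\mu(L)+2=2\mu(X)$.

\medskip\noindent{\bf Case 2.} $X$ is not a witness for any element.

Let $L$ be a maximal proper tight subset of $X$. Call the elements of $K(X)\setminus K(L)$ {\it new}, and fix a witness $W_u\subseteq X$ for each new $u$. Then $L$ does not meet $W_u-u$. For otherwise, by Claim~\ref{uncross}(b), either $u\in K(L)$, or $L\cup W_u$ is a witness that properly contains $L$ and so equals $X$.

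\medskip\noindent{\bf Subcase 2.1.} No new element lies in $L$.

Then every $W_u$ is contained in one of the maximal tight subsets $X_1,\dots,X_q$ of $X\setminus L$. These are disjoint by Claim~\ref{uncross}(a). By induction and Claim~\ref{uncross}(c),
$$d(K(X))\le d(K(L))+\sum_id(K(X_i))\le2\mu(L)+2\sum_i\mu(X_i)\le2\mu(X).$$

\noindent{\bf Subcase 2.2.} Some new element $u$ lies in $L$.

Then $L\cap W_u=\{u\}$. The tight set $L\cup W_u$ properly contains $L$, so it equals $X$, and $W_u=(X\setminus L)+u$. The set $\{u\}$ is tight, so $\mu(\{u\})=0$, and Claim~\ref{uncross}(a) gives $\mu(X)=\mu(L)+\mu(W_u)$.

Suppose that $v\ne u$ is another new element of $L$. Then likewise $W_v=(X\setminus L)+v$. By Claim~\ref{uncross}(b), $W_u\cup W_v$ is a witness for $v$. The set $L$ meets $(W_u\cup W_v)-v$ in $u$, so a second application of Claim~\ref{uncross}(b) gives $v\in K(L)$, a contradiction.

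Thus every new element $v\ne u$ has $W_v\subseteq X\setminus L\subseteq W_u$, and so $K(X)\subseteq K(L)\cup K(W_u)$. Also $W_u\ne X$, since $X$ is not a witness. By induction, $d(K(X))\le2\mu(L)+2\mu(W_u)=2\mu(X)$.
\end{proof}

We can now finish the proof of the lemma. The maximal tight subsets $X_1,\dots,X_q$ of $Y$ are disjoint, and every witness is contained in one of them. So by Claim~\ref{fewwitnesses},
$$\textstyle d(K(Y))\le2\sum_i\mu(X_i)\le2\mu(\bigcup_iX_i)\le2t.$$
If the lemma fails, then $Y\setminus N\subseteq K(Y)$ by Claim~\ref{nowitness}. Since $Y\cap N$ is a $g$-matching,
$$2t\ge d(Y\setminus N)=|Y\setminus N|-t+\varphi(Y\cap N)=|Y|-t.$$
Thus $|Y|\le3t$. Our hypothesis on $N$ and submodularity give $g(Z\cup N)=g(Z)$. Therefore
$$2|N|=g(N)\le g(Z)=k+|S|+|Y|\le k+|S|+3t=4k-2|S|,$$
which contradicts $|N|>2k-|S|$.
\end{proof}

\subsection{FindFlat}

\begin{proof}[Proof of Theorem~\ref{poly}:]
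Let FindFlat be the following algorithm.

\begin{algorithmic}[1]
\Function{FindFlat}{$\cM,g$}
\State $I:=\emptyset$ and $(Z,S):=(\emptyset,\emptyset)$
\Loop
  \State $k:=|I|$, $Q:=\cl(S)$, and $N:=$ the set returned by the selector for $E\setminus Q$
  \If{$|N|\le2k-|S|$}
    \State \Return $I$ and $Q$
  \EndIf
  \Repeat
    \If{some $e\in N$ has $g(Z+e)>g(Z)$}
      \State $Z:=Z+e$
    \Else
      \State $Z:=Z-u$ for an element $u$ as in Lemma~\ref{delete}
    \EndIf
    \If{$\val(Z)\ge k+1$}
      \State Replace $I$ by a set of size $k+1$ given by Lemma~\ref{mextract}, and put $(Z,S):=(I,I)$
    \Else
      \State $S:=\{v\in S:\varphi(Z-v)=k-1\}$
    \EndIf
  \Until{$I$ or $S$ has changed}
\EndLoop
\EndFunction
\end{algorithmic}

By Lemmas~\ref{mextract}, \ref{add} and~\ref{delete}, at the start of every iteration of either loop, $I$ is a $g$-matching independent in $\cM$ and $(Z,S)$ is a scaffold of value $|I|$. (After a deletion, line 17 leaves $S$ unchanged by~\eqref{coloop}.) Since $r(Q)=|S|$, the output satisfies $r(Q)+|N|\le2|I|$.

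Each iteration of the inner loop adds an element of $N\setminus Z$ to $Z$ or removes an element of $Z\setminus N$. So this loop ends after at most $|E|$ iterations, and when it does, $(|I|,|I|-|S|)$ has increased lexicographically. Both coordinates lie between $0$ and $|E|$. Hence the outer loop runs at most $(|E|+1)^2$ times.

It remains to implement line 12, which we do by testing each candidate $u$. We can compute $\val(Z-u)$. By~\eqref{coloop}, the pair $(Z-u,S)$ is a scaffold of value $k$ exactly when $\varphi(Z-u)=k$ and, for each $v\in Z\setminus(S+u)$, the minimum of $h_{Z-u}$ over the sets containing $v$ is at least $k+1$. Each of these tests is a submodular minimisation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{three}:]
Apply Theorem~\ref{poly} with $r=r_0$ and $g=r_1+r_2$. The $g$-matchings are the sets independent in the last two matroids. For $U\subseteq E$, Edmonds' matroid intersection algorithm (see~\cite[Chapter 41]{SchrijverBook}) finds in polynomial time a $g$-matching $N\subseteq U$ and a partition $U=E_1\cup E_2$ with $r_1(E_1)+r_2(E_2)=|N|$. Use this as the selector. Take $E_0=Q$, and take $E_1$ and $E_2$ from the last call.
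\end{proof}

\section{Applications}\label{apps}

We give three short consequences. In each case the existence statement was known, or follows directly from~\cite{AH} or~\cite{AB}. The algorithm is the new part.

\subsection{Rainbow Matchings}

A matching in an edge-coloured multigraph is {\it rainbow} if its edges have distinct colours. In the proof of Theorem~\ref{main}, we needed the link to be bipartite only to compute $J$ and to convert it into a cover. Using Edmonds' maximum matching algorithm (see~\cite[Chapter 24]{SchrijverBook}) as the selector gives the following.

\begin{corollary}
There is a polynomial-time algorithm that takes as input a loopless multigraph whose edges have $m$ colours. It finds a rainbow matching $M$ and a set $\cB$ of colours such that every matching using only colours from $\cB$ has at most $2|M|-(m-|\cB|)$ edges.
\end{corollary}

\subsection{Vertex Capacities}

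Let $H$ be 3-partite, and let $b$ assign a non-negative integer to each vertex. A {\it $b$-matching} is a set of edges containing each vertex $v$ at most $b(v)$ times.

\begin{corollary}
There is a polynomial-time algorithm that takes $H$ and $b$ as input. It finds a $b$-matching $M$, a set $W$ of vertices and a set $F$ of edges, such that every edge outside $F$ meets $W$ and $b(W)+|F|\le2|M|$.
\end{corollary}
\begin{proof}[Proof:]
Let the parts be $A_0,A_1,A_2$. Apply Theorem~\ref{three} with $r_j(X)=\sum_{v\in A_j}\min\{b(v),\deg_X(v)\}$, where $\deg_X(v)$ is the number of edges of $X$ containing $v$. For each $j$ and each $v\in A_j$, put $v$ into $W$ if $b(v)\le\deg_{E_j}(v)$. Otherwise put the edges of $E_j$ containing $v$ into $F$. Then $b(W)+|F|=\sum_jr_j(E_j)$.
\end{proof}

\subsection{Packing and Covering Triangles}

Tuza conjectured that the triangles of any graph can be met by at most twice as many edges as the largest number of edge-disjoint triangles. Aparna Lakshmanan, Bujt\'as and Tuza~\cite{ABT} used Theorem~\ref{aharoni} to prove this for graphs whose edges can be 3-coloured so that every triangle receives all three colours. Given such a colouring, the triangles form a 3-partite hypergraph on the edge set, and Theorem~\ref{main} applies. A proper vertex 4-colouring yields such an edge colouring, by pulling back a proper 3-edge-colouring of $K_4$.

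\begin{corollary}
There is a polynomial-time algorithm that takes as input a graph with a proper vertex 4-colouring. It finds a set $M$ of edge-disjoint triangles and a set of at most $2|M|$ edges meeting every triangle.
\end{corollary}

\section{Concluding remarks}\label{concrem}

The factor $2$ in Theorems~\ref{main} and~\ref{three} is best possible. The four edges $abc$, $ab'c'$, $a'bc'$ and $a'b'c$ intersect pairwise and have no common vertex, so they form a hypergraph with $\nu=1$ and $\tau=2$. We have not tried to optimise the running times.

The general question raised in~\cite{GH} remains open for the Aharoni--Haxell theorem itself. Here is its simplest case. Suppose that in an edge-coloured graph, every nonempty set $\cB$ of colours contains a matching with more than $2(|\cB|-1)$ edges. Can a matching with one edge of each colour be found in polynomial time? An affirmative answer would follow from Theorem~\ref{pit} with $1$ in place of the coefficient $\frac12$ in conclusion (2). The loss in our argument comes from the vertices of $J$ that have neighbours in two singles. FindPIT pays for these vertices and never explores them. An alternating tree does explore them, but we have not found a measure of progress that survives both this branching and our exchanges.

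Finally, the known characterisation of the hypergraphs with $\tau=2\nu$~\cite{HNS} has a long topological proof. In Lemma~\ref{stop} the cost of each piece is explicit. It would be interesting to know whether this leads to a short proof of that characterisation, or to a stability version of it.

\end{document}
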